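# High-dimensional chaos for Korteweg–de Vries equation with weak damping and white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the periodic KdV equation with small damping $a$ and white-in-time noise of amplitude $\sqrt a$ is chaotic in arbitrarily many directions. For every $n$, its $n$-th Lyapunov exponent is at least $a^{1/3+o(1)}$ as $a\to0$. Moreover, two solutions driven by the same noise do not synchronize. The main tool is a criterion that turns finite-time growth of the linearized flow into a lower bound for each Lyapunov exponent. It rests on nonlinear smoothing, control along trajectories and the symplectic structure. Integrability is used only to verify the criterion.

## 1. Introduction

This paper concerns the sensitivity to initial data of the damped and randomly forced KdV equation on $\mathbb T=\mathbb R/2\pi\mathbb Z$,
$$du+(\partial_x^3u+u\,\partial_xu+au)\,dt=\sqrt a\,dW. \tag{1.1}$$
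The solution has mean zero, $a>0$ is the damping, and $W$ is a Wiener process. The factor $\sqrt a$ is the fluctuation–dissipation scaling, under which the mean energy of a stationary solution does not depend on $a$.

The statistics of the random KdV equation forget the initial state. Glatt-Holtz, Martinez and Richards [GMR] proved unique ergodicity for white noise. Chen, Xiang, Zhang and Zhao [CXZZ] proved exponential mixing for bounded localized noise.

Such forgetting can happen in two ways. Solutions driven by the same noise may merge, as they do for large damping [GMR]. Or nearby solutions may separate exponentially, as one expects in a model of turbulence. No single term of (1.1) suggests the second behavior: the KdV flow is integrable, the damping contracts, and the noise cancels from the difference of two solutions. We show that it nevertheless occurs, and that the number of unstable directions tends to infinity as $a\to0$.

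### 1.1. Main results

**Setting of noise.** *Let*
$$W(t,x)=\sum_{k\ge1}2b_k\operatorname{Re}\big(\beta_k(t)e^{ikx}\big),$$
*where the real and imaginary parts of the $\beta_k$ are independent standard Brownian motions. We assume $B^{-1}k^{-p}\le b_k\le Bk^{-p}$ for some $B\ge1$ and some integer $p\ge5$.*

Put $m=p-1$. Equation (1.1) is globally well posed in $\dot H^m$ and has invariant measures; see [GMR]. Throughout, $\mu$ is any ergodic invariant measure on $\dot H^m$, and $u(t)$, $t\in\mathbb R$, is the corresponding stationary solution. We do not use the uniqueness of $\mu$.

The linearization of (1.1) along $u$ is $\Phi(t,s)=e^{-a(t-s)}M(t,s)$, where $M(t,s)$ is the solution operator of
$$\partial_tv+\partial_x^3v+\partial_x(uv)=0. \tag{1.2}$$
Let $s_n$ denote the $n$-th singular value. By Kingman's theorem for exterior powers, the Lyapunov exponents in $\dot L^2$,
$$\lambda_n=\lim_{t\to\infty}\frac1t\log s_n(\Phi(t,0)),$$
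exist almost surely and in $L^1$, and are deterministic.

**Main Theorem.** *Given $n\in\mathbb N^+$ and $\gamma>0$, there exists $a_0>0$, depending only on $n$, $\gamma$ and $(b_k)$, such that for $0<a\le a_0$,*
$$\lambda_1\ge\lambda_2\ge\dots\ge\lambda_n\ge a^{1/3+\gamma}.$$

The instability is also visible in the nonlinear equation.

**Theorem 1.1** (No synchronization). *Let $a$ be sufficiently small. Let $u,u'$ solve (1.1) with the same noise, with initial data of law $\mu$ that are independent of each other and of the noise. Then*
$$\lim_{\rho\to0}\ \sup_{t\ge0}\ \mathbb P\big(\|u(t)-u'(t)\|_{L^2}<\rho\big)=0.$$

**Remark 1.2.** The $b_k$ need not be small, and no formula for $\mu$ is required. The noise acts on every mode with power-law amplitudes, as in [HPRY, LLL], so the localized noise of [CXZZ] is not covered. The power $1/3$ is the exact order for a single oscillator [Ba]. We do not prove a matching upper bound for (1.1).

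### 1.2. Strategy of proof

Growth of $M$ on a finite interval usually gives no lower bound on the exponents, since the later evolution may undo it. In infinite dimensions a tangent vector may also escape to high frequencies, where (1.2) is almost isometric. We show that these two effects cost only a fixed power of $a$. The proof has two parts.

- (Finite-time criterion) There is a constant $K$ with the following property. If $M(T_0,0)$ expands a certain $n$-dimensional space by $a^{-K}$ with probability $\pi$, then $\lambda_n\ge\pi/T_0-2a$. See Theorem 4.1.
- (Finite-time growth) For every $K$, this expansion occurs in a time $T_0$ of order $a^{-1/3}\log(1/a)$, with $\pi\gtrsim a^{\gamma/2}$. See Theorem 5.1. The noise turns a variation of the KdV angles into a variation of the actions, and the twist turns it back into a larger variation of the angles.

For the criterion, we use a control that bends the trajectory during a short time and then returns it exactly to its original course. This changes the tangent flow, leaves the past and the future fixed, and hardly changes the law of $u$. It follows that a subspace produced by the past is transversal to a subspace produced by the future, with polynomial bounds. The symplectic structure then prevents tangent vectors from shrinking by more than a polynomial factor. Hence expansion factors multiply, up to a polynomial loss.

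### 1.3. Prior works

#### 1.3.1. Lyapunov exponents of randomly forced systems

Bedrossian, Blumenthal and Punshon-Smith [BBP, BP] proved $\lambda_1>0$ for the Lorenz-96 and Galerkin–Navier–Stokes systems in the scaling of (1.1). Their method is finite-dimensional. For the full two-dimensional Navier–Stokes equations, Hairer, Punshon-Smith, Rosati and Yi [HPRY] obtained finite lower bounds on $\lambda_1$, and the projective process is studied in [LLL, PR]. These results do not give positivity.

Lu, Wang and Young [LWY] constructed strange attractors with one unstable direction for periodically kicked parabolic equations. Chaos in the deterministic damped KdV equation was observed numerically in [CR]. We know of no earlier proof of a positive exponent for the randomly forced KdV equation.

The interplay of twist and noise is well understood for one degree of freedom; see [PW, BG, CE, Ba]. The planar model in Section 5 is the nilpotent system of [PW, BG]. The doubling argument in Section 4.3 is in the spirit of Goldstein and Schlag [GS]. Theorem 1.1 adapts an idea of Ledrappier and Young [LY].

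#### 1.3.2. Random KdV equation

Kuksin and Piatnitski [KuP] studied the scaling of (1.1), with viscous damping, in Birkhoff coordinates. From [CXZZ] we take the idea of combining control along trajectories with the normal form smoothing of [BIT, ET]. There the control serves to stabilize, whereas here it serves to prove instability. The singular feedback in Section 3 comes from coupling by change of measure [Wa]. Lemma 3.2 plays the role that Norris-type lemmas play in [HM].

### 1.4. Organization

Section 2 collects preliminary estimates, and Section 3 constructs the control. Section 4 proves the criterion, and Section 5 verifies it. Section 6 proves the two main results. The Appendix treats the linearized equation.

### 1.5. A guide of notations

*Function spaces.* Integrals over $\mathbb T$ use the normalized measure. The mean-zero space $\dot H^s$ has norm $\|v\|_s^2=\sum_{k\ne0}|k|^{2s}|\hat v(k)|^2$. We write $\mathcal H=\dot H^{-1/2}$, with norm $|\cdot|$ and inner product $\langle\cdot,\cdot\rangle$. In Sections 2–4, adjoints and singular values refer to $\mathcal H$ unless stated otherwise. A subspace is *$P$-regular* if $\|v\|_1\le P|v|$ on it.

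*Operators.* $\Pi_R$ is the projection on the modes $|k|\le R$, and $S(t)=e^{-t\partial_x^3}$. The operator $\partial_x^{-1}$ removes the mean and takes the mean-zero primitive. $\mathsf J$ is the Fourier multiplier $-i\operatorname{sgn}k$.

*Paths.* For a compact interval $I$, the space $\mathcal X_I$ consists of the continuous $w\colon\mathbb R\to\dot H^3$ vanishing outside $I$, with norm $\|w\|=\sup_t\|w(t)\|_3$. A path $u$ is *$P$-tame on $I$* if
$$\|u(t)\|_m<P,\qquad\|u(t)-u(s)\|_3\le P|t-s|^{1/12}\qquad(s,t\in I).$$

*Constants.* We fix $n$ and assume $a\le1/2$. Constants $c,C$ may depend on $n$ and $(b_k)$, but never on $a$, $\mu$ or $P$. **The letters $P$ and $Q$ always denote numbers at least $a^{-C_*}$**, where $C_*$ is a sufficiently large constant. Bases and singular vectors are chosen measurably.

## 2. Preliminary on moments and nonlinear smoothing

### 2.1. Energy

Write $W=\sum_jg_jw_j$, with independent real Brownian motions $w_j$ and trigonometric monomials $g_j$. Set
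$$\mathcal LF(u)=-dF(u)u+\tfrac12\sum_jd^2F(u)[g_j,g_j],\qquad\Gamma F(u)=\sum_j(dF(u)g_j)^2.$$
The KdV flow conserves
$$\mathcal E(u)=\|u\|_1^2-\tfrac13\int u^3+C_0\|u\|_0^4.$$
We have $|\int u^3|\le\|u\|_1^2+C\|u\|_0^4$. So for $C_0$ large, both $\mathcal E(u)$ and $d\mathcal E(u)u$ are comparable to $\|u\|_1^2+\|u\|_0^4$.

By Itô's formula in $\dot H^1$, the process $\psi(\mathcal E(u(t)))$ has drift $a\mathcal L\psi(\mathcal E)$. A direct computation gives $\mathcal L\mathcal E\le-c\mathcal E+C$ and $\Gamma\mathcal E\le C(1+\mathcal E)^{3/2}$. Thus $\mathcal L\mathcal E^q\le-c\mathcal E^q+C_q$ for $q\geq2$. Consequently
$$\int\mathcal E^q\,d\mu\le C_q,\qquad\int\mathcal L\psi(\mathcal E)\,d\mu=0, \tag{2.1}$$
the latter for every $C^2$ function $\psi$ that vanishes for large arguments.

### 2.2. Normal form transformation

With $U=\partial_x^{-1}u$, define
$$\mathcal K(u)=\tfrac16\Big(U^2-\int U^2\Big)+\tfrac1{54}\partial_x^{-1}(U^3),\qquad\mathcal N(u)=u+\mathcal K(u).$$

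**Lemma 2.1** (Nonlinear smoothing). *Let $u$ be continuous in $\dot H^3$ and solve (1.1) with an additional adapted force $f\,dt$, continuous in $\dot L^2$. Then*
$$d\mathcal N(u)+(\partial_x^3+a)\mathcal N(u)\,dt=\mathcal R(u)\,dt+(1+d\mathcal K(u))(f\,dt+\sqrt a\,dW). \tag{2.2}$$
*Here $\mathcal K$ and $\mathcal R$ are continuous polynomial maps $\dot H^s\to\dot H^{s+1}$ for $1\le s\le m$, with bounds uniform in $a$.*

**Proof.** Let $\mathcal A=\partial_t+\partial_x^3$. The Leibniz rule gives
$$\mathcal A(U^2)=2U\mathcal AU+3\partial_x(u^2),\qquad\mathcal A(U^3)=3U^2\mathcal AU+9\partial_x(Uu^2)-3u^3.$$
For the unperturbed KdV equation, $\mathcal Au=-\frac12\partial_x(u^2)$ and $\mathcal AU=-\frac12(u^2-\|u\|_0^2)$. Hence in that case
$$\mathcal A\mathcal N(u)=\mathcal R_0(u):=\tfrac16\|u\|_0^2\,U-\tfrac1{18}\partial_x^{-1}\Big(u^3+\tfrac12U^2(u^2-\|u\|_0^2)\Big).$$
Itô's formula in $\dot L^2$ now gives (2.2), with
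$$\mathcal R=\mathcal R_0+a\mathcal K+a\mathcal L\mathcal K.$$
The mapping properties hold because $H^s$ is an algebra. ∎

**Lemma 2.2.** *The norm of $u$ in $C([0,1];\dot H^m)\cap C^{1/12}([0,1];\dot H^3)$ is bounded in $L^q(\mathbb P)$ by $C_qa^{-C}$, for every $q<\infty$. In particular, if $|I|\le P$, then $u$ is $P$-tame on $I$ with probability at least $1-P^{-2}$.*

**Proof.** By (2.1), we may start Duhamel's formula for (2.2) at time $-\infty$. The Minkowski and Burkholder inequalities then bound the moments of $\|\mathcal N(u)\|_{s+1}$ by those of $C_qa^{-1}(1+\|u\|_s)^4$, for $1\le s\le m-1$. The same holds for $u=\mathcal N(u)-\mathcal K(u)$.

Induction from (2.1) gives the bound in $\dot H^m$. The same induction, with Itô's formula for $\mathcal E$ as its first step, bounds the supremum over $[0,1]$. By (1.1), $u$ is $\frac13$-Hölder in $\dot L^2$, and we interpolate with $\dot H^4$. The last assertion follows from Chebyshev's inequality. ∎

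### 2.3. The linearized equation

The following facts are deterministic and are proved in the Appendix. We write $M^u$ when the path needs to be indicated.

**Lemma 2.3.** *Let $u\in C(\mathbb R;\dot H^3)$ and $M=M(t,s)$.*

1. *For $-1\le r\le2$, we have $\|M\|_{\mathcal L(\dot H^r)}\le\exp\big(C|\int_s^t\|u\|_3|\big)$.*
2. *We have $M^*=\mathsf JM^{-1}\mathsf J^{-1}$. The contraction $A=(1+(M^*M)^{-1})^{-1/2}$ satisfies $|Av|\le|Mv|$ and $s_n(A\Pi_n)\ge1/2$.*
3. *If $u$ is $P$-tame on $[0,T]$ and $T\le P$, then solutions of (1.2) satisfy*
$$\sup_{[0,T]}\|v\|_1\le P^C\Big(\|v(0)\|_1+\sup_{[0,T]}|v|\Big).$$
4. *Let $I=[s,t]$ with $|I|\le1$ and $\int_I\|u\|_3\le1$. For $w\in\mathcal X_I$ with $\|w\|\le1$,*
$$\Big|M^{u+w}v-M^uv+\int_s^tM^u(t,r)\,\partial_x\big(w(r)M^u(r,s)v\big)dr\Big|\le C\|w\|^{3/2}\|v\|_1,$$
*and the integral has norm at most $C\|w\|\|v\|_1$.*

## 3. Perturbation along trajectory by control

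Let $I$ be a compact interval with $|I|\le1$. A *$P$-profile on $I$* is a deterministic real function $h\in\mathcal X_I$ whose norm in $C^1(I;\dot H^{p+3})$ is at most $P$.

We would like to replace $u$ by $u+zh$ for small $z\in\mathbb R$. The required force contains $\partial_x(uh)$, which is not in the Cameron–Martin space $\dot H^p$. Nonlinear smoothing allows us to repair this by a small correction.

**Proposition 3.1** (Control with exact return). *There is $C$ such that the following holds. For every $P$-profile $h$ on $I$ and $|z|\le P^{-C}$, there is a process $u^z$ on the same probability space such that:*

1. *the laws of the paths $u^z$ and $u$ differ by at most $1/P$ in total variation;*
2. *if $\sup_I\|u\|_m<P$, then $u^z-u\in\mathcal X_I$ and $\|u^z-u-zh\|\le|z|/P$.*

**Proof.** Assume $I=[0,\tau]$. Put
$$\theta=\tau\wedge\inf\{t\ge0:\|u(t)\|_m\ge P\},\qquad\Lambda=P^4,\qquad\kappa(t)=\frac{\Lambda}{\tau-t}.$$

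*Step 1 (construction).* On $[0,\theta)$ let $w=zh+r$, where
$$\partial_tr+\partial_x^3r+ar+\partial_x\big(uw+\tfrac12w^2\big)=-\kappa r,\qquad r(0)=0.$$
This equation is locally solvable in $\dot H^3$ by the energy method, and $r$ is adapted. As long as $\|r\|_3\le1$,
$$\tfrac d{dt}\|r\|_3\le(CP-\kappa)\|r\|_3+CP^2|z|\le-\tfrac\kappa2\|r\|_3+CP^2|z|.$$
For $\Lambda'>1$ we have
$$\int_0^t\Big(\frac{\tau-t}{\tau-t'}\Big)^{\Lambda'}dt'\le\frac{\tau-t}{\Lambda'-1}. \tag{3.1}$$
Hence $r$ exists on $[0,\theta)$ and $\kappa\|r\|_3\le CP^2|z|$. In particular $\|r\|_3\le|z|/P$, and $r(t)\to0$ as $t\to\tau$ if $\theta=\tau$. The process $\tilde u=u+w$ solves (1.1) with the additional force
$$f=z(\partial_t+\partial_x^3+a)h-\kappa r.$$

*Step 2 (regularity of the force).* We show by induction on $s=3,\dots,p$ that
$$\sup_{t<\tau}\big\|\mathbf 1_{t<\theta}\,\kappa(t)\|r(t)\|_s\big\|_{L^q(\mathbb P)}\le C_qP^C|z|\qquad\text{for all }q<\infty. \tag{3.2}$$
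Step 1 gives the case $s=3$. Suppose (3.2) holds for some $s\le m$. Since $\|h(t)\|_s\le P(\tau-t)$, the same bound holds for $\kappa\|w\|_s$, and also for $\|f\|_s$.

Write $[F]=F(\tilde u)-F(u)$, and let $\varrho=[\mathcal N]-zh=r+[\mathcal K]$. By (2.2),
$$d\varrho+(\partial_x^3+a+\kappa)\varrho\,dt=\big(\kappa[\mathcal K]+[\mathcal R]+d\mathcal K(\tilde u)f\big)dt+\sqrt a\,[d\mathcal K]\,dW,\qquad\varrho(0)=0.$$
We have $\|u\|_s\le P$ before $\theta$. By Lemma 2.1 and Hölder's inequality, the drift is bounded in $L^q(\mathbb P;\dot H^{s+1})$ by $C_qP^C|z|$. So is $\kappa$ times the diffusion coefficient, in Hilbert–Schmidt norm.

The propagator from $t'$ to $t$ has norm at most $(\frac{\tau-t}{\tau-t'})^\Lambda\le\kappa(t')/\kappa(t)$. We use (3.1) for the drift and Burkholder's inequality for the stochastic integral. This bounds $\kappa\|\varrho\|_{s+1}$, and (3.2) follows for $s+1$.

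*Step 3 (change of measure).* Let $\widetilde W(t)=W(t)+a^{-1/2}\int_0^{t\wedge\theta}f$ for $t\geq0$. The relative entropy of an adapted shift of a Wiener process is at most half the expected squared Cameron–Martin norm of the shift [BKS, Appendix A]. We apply this conditionally on the past. By (3.2) with $s=p$, the entropy is at most $P^Cz^2/a$.

Let $u^z$ equal $u$ for $t\le0$ and solve (1.1) with noise $\widetilde W$ for $t\ge0$. Pinsker's inequality gives (1). By uniqueness, $u^z=\tilde u$ on $[0,\theta)$. If $\theta=\tau$, then $u^z(\tau)=u(\tau)$, so the two solutions agree afterwards. This proves (2). ∎

The next lemma says that a functional of the path is rarely small where its derivative is not.

**Lemma 3.2** (Non-concentration). *There is $C$ such that the following holds. Let $h$ be a $P$-profile on $I$, let $g\colon C(\mathbb R;\dot H^3)\to\mathbb C$, and let $\mathcal S$ be a measurable set of paths. Suppose that every $u\in\mathcal S$ satisfies $|g(u)|\le P^{-C}$ and admits a linear map $L\colon\mathcal X_I\to\mathbb C$ with*
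$$\|L\|\le P,\qquad|Lh|\ge1/P,\qquad|g(u+w)-g(u)-Lw|\le P\|w\|^{3/2}\quad(\|w\|\le1).$$
*Then $\mathbb P(u\in\mathcal S)\le1/P$.*

**Proof.** Apply Proposition 3.1 with $Q=P^5$ in place of $P$. Use the values $z_j=jz_0$ for $1\le j\le J=\lceil2P\rceil$, where $z_0=P^{-C'}$ and $C'$ is large.

Suppose that $\sup_I\|u\|_m<Q$ and $u^{z_j}\in\mathcal S$. For $k\ne j$, we expand $g$ at $u^{z_j}$ and obtain
$$|g(u^{z_k})-g(u^{z_j})|\ge\frac{z_0}P-\frac{2PJz_0}Q-P(2JPz_0)^{3/2}\ge\frac{z_0}{2P}.$$
With $C=C'+2$, this shows $u^{z_k}\notin\mathcal S$. So outside an event of probability $Q^{-2}$, at most one of the paths $u^{z_j}$ lies in $\mathcal S$. Summing over $j$ gives
$$J\big(\mathbb P(u\in\mathcal S)-Q^{-1}\big)\le1+JQ^{-2},$$
which proves the lemma. ∎

**Remark 3.3.** The statements of Lemmas 2.2 and 3.2 do not involve the direction of time. They therefore also hold for the process $u(-t,-x)$. Equation (1.2) is invariant under this reflection.

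## 4. A finite-time criterion for Lyapunov exponents

We follow the $n$-dimensional space
$$V_t=\operatorname{span}\big\{\cos(kx+\arg\hat u(t,k)):1\le k\le n\big\},\qquad\arg0:=0.$$
For $K,T_0>0$, let
$$\pi(K,T_0)=\mathbb P\big(\|M(T_0,0)v\|_0\ge a^{-K}\|v\|_0\ \text{ for all }v\in V_0\big).$$

**Theorem 4.1** (Finite-time criterion). *There is $K$, depending only on $n$ and $(b_k)$, such that for $a\le1/2$ and $1\le T_0\le1/a$,*
$$\lambda_n\ge\frac{\pi(K,T_0)}{T_0}-2a.$$
*The same bound holds for the $n$-th exponent computed in $\dot H^1$.*

### 4.1. Transversality via resonant perturbations

**Proposition 4.2** (Transversality). *Let $t-s\ge1/P$. Let $V$ be an $n$-dimensional subspace of $\mathcal H$ and $A$ a contraction of $\mathcal H$. Assume both are measurable functions of the path $u$ outside $(s,t)$. Then the following implication holds with probability at least $1-1/P$. If*
$$\int_s^t\|u\|_3\le1,\qquad V\text{ is }P\text{-regular},\qquad s_n(A\Pi_P)\ge1/2,$$
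*then $|AM(t,s)v|\ge P^{-C}|v|$ for all $v\in V$.*

The proof uses perturbations of $u$ that move one Fourier mode of $v$ to another. We complexify $\mathcal H$, taking the inner product linear in its second argument. An orthonormal basis is $e_k=|k|^{1/2}e^{ikx}$, $k\ne0$.

Let $N\ge P^2$ be an integer. Put $\tau=N^{-3/2}$, $t_\alpha=\alpha\tau$ and $I_\alpha=[t_{\alpha-1},t_\alpha]$ for $1\le\alpha\le2n$. Fix $\phi\in C_c^\infty(0,1)$ with $\phi\ge0$ and $\int\phi=1$, and let $\phi_\alpha(t)=\tau^{-1}\phi((t-t_{\alpha-1})/\tau)$.

Let $j,l$ be nonzero integers such that one of $|j|,|l|$ is at most $N/2$ and the other lies in $[N,2N]$. Define
$$h^\alpha_{j,l}(t,x)=\frac{i\operatorname{sgn}l}{\sqrt{|jl|}}\,\phi_\alpha(t)\,e^{i(l-j)x+i(l^3-j^3)t}.$$
Let $E_{j,l}$ be the operator that sends $e_j$ to $e_l$, sends $e_{-l}$ to $-\operatorname{sgn}(jl)e_{-j}$, and annihilates the other $e_k$. Finally, put
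$$X(h)v=-\int M(0,t)\,\partial_x\big(h(t)M(t,0)v\big)\,dt.$$

**Lemma 4.3.** *If $\|u\|_3\le P$ on $[0,t_{2n}]$, then $\|X(h^\alpha_{j,l})-E_{j,l}\|_{\mathcal L(\mathcal H)}\le CPN^{-1/2}$.*

**Proof.** Put $q=l-j$ and $\nu=l^3-j^3$. Then
$$-\partial_x(h^\alpha_{j,l}e_k)=\phi_\alpha e^{i\nu t}\gamma_ke_{k+q},\qquad\gamma_k=\operatorname{sgn}\big(l(k+q)\big)\sqrt{|k(k+q)|/|jl|}.$$
The resonance function factorizes:
$$\Omega_k=\nu+k^3-(k+q)^3=3q(j-k)(k+l).$$
It vanishes exactly for $k=j$ and $k=-l$, and these two terms form $E_{j,l}$. For the other $k$, set $\mathsf Ge_k=\gamma_k(i\Omega_k)^{-1}e_{k+q}$. Set $\mathsf Ge_j=\mathsf Ge_{-l}=0$.

For $k\neq j,-l$, let $D=|k-j||k+l|$. Then $D\ge|j+l|/2\ge N/4$. The identity $k(k+q)=(k-j)(k+l)+jl$ gives $\gamma_k^2\le5D/N$. Hence $|\gamma_k/\Omega_k|\le CN^{-3/2}D^{-1/2}$. Also $|k|+|k+q|\le C(N+D^{1/2})$. Therefore
$$\|\mathsf G\|\le CN^{-2},\qquad\|\partial_x\mathsf G\|+\|\mathsf G\partial_x\|\le CN^{-1}.$$
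Let $\mathsf Uv=\partial_x(uv)$. Multiplication by $u$ has norm at most $CP$ on $H^{\pm1/2}$, so $\|\mathsf U\mathsf G-\mathsf G\mathsf U\|\le CP/N$.

Write $M=M(t,0)$. We differentiate $\phi_\alpha e^{i\nu t}M^{-1}\mathsf GM$ and integrate in time. This gives
$$X(h^\alpha_{j,l})=\int e^{i\nu t}M^{-1}\big(\phi_\alpha E_{j,l}-\phi_\alpha'\mathsf G-\phi_\alpha(\mathsf U\mathsf G-\mathsf G\mathsf U)\big)M\,dt.$$
The last two terms contribute $O(\tau^{-1}N^{-2}+P/N)$.

For $|k|\le2N$ and $0\le t\le t_{2n}$, Duhamel's formula gives
$$|(M^{\pm1}-S(\pm t))e_k|\le C\tau PN=CPN^{-1/2}. \tag{4.1}$$
By Lemma 2.3(2), the same bound holds for $(M^*-S(-t))e_k$. So in the first term we may replace $M$ by $S(t)$. Finally, $e^{i\nu t}S(-t)E_{j,l}S(t)=E_{j,l}$. ∎

**Proof of Proposition 4.2.** Take $N=\lceil P^{4n+4}\rceil$. We transport $V$ by $M$ to the last subinterval of length $2n\tau$, and translate that subinterval to $[0,t_{2n}]$. By Lemmas 2.2 and 2.3(1), it suffices to work on the event that
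$$\sup_{[0,t_{2n}]}\|u\|_3\le P,\qquad V\text{ is }CP\text{-regular},\qquad s_n(A\Pi_P)\ge1/2. \tag{4.2}$$

Let $v_1,\dots,v_n$ be an orthonormal basis of $V$. Let $\eta_1,\dots,\eta_n$ be the leading left singular vectors of $A\Pi_P$. Put
$$\mathbf v=v_1\wedge\dots\wedge v_n,\qquad\boldsymbol\xi=A^*\eta_1\wedge\dots\wedge A^*\eta_n.$$
The matrix $\langle\eta_\alpha,AM(t_{2n},0)v_\beta\rangle$ has bounded entries. It is therefore enough to bound its determinant $\langle\boldsymbol\xi,\Lambda^nM(t_{2n},0)\mathbf v\rangle$ from below by $P^{-C}$ in modulus.

Consider indices $0<|j_\alpha|,|l_\alpha|\le P$ and distinct integers $N_\alpha\in[N,2N]$, for $1\le\alpha\le n$. There are at most $P^C$ such choices. For each one, put
$$h_\alpha=h^\alpha_{j_\alpha,N_\alpha},\qquad h_{n+\alpha}=h^{n+\alpha}_{N_\alpha,l_\alpha}.$$
For an operator $X$, let $\widehat X$ denote its extension to $\Lambda^n\mathcal H$ as a derivation. Define
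$$f_\beta=\big\langle\boldsymbol\xi,\ \Lambda^nM(t_{2n},0)\,\widehat{X(h_{2n})}\cdots\widehat{X(h_{\beta+1})}\,\mathbf v\big\rangle,\qquad0\le\beta\le2n.$$
The determinant is $f_{2n}$.

*Step 1 ($f_0$ is large for some choice).* The projections of $\mathbf v$ and $\boldsymbol\xi$ by $\Lambda^n\Pi_P$ have norm at least $2^{-n}$. So we can choose the $j_\alpha$ such that the coefficient $c_{\mathbf v}$ of $e_{j_1}\wedge\dots\wedge e_{j_n}$ in $\mathbf v$ has modulus at least $P^{-n}$. We choose the $l_\alpha$ in the same way for $\boldsymbol\xi$.

In $f_0$, replace each $X(h_\alpha)$ by the corresponding operator $E$, and replace $\mathbf v$ by $\Lambda^n\Pi_{N-1}\mathbf v$. The error is $O(PN^{-1/2})$. The first $n$ operators produce $c_{\mathbf v}\,e_{N_1}\wedge\dots\wedge e_{N_n}$. The next $n$ turn this into
$$c_{\mathbf v}\,(e_{l_1}\wedge\dots\wedge e_{l_n}+\mathbf r).$$
Here $\mathbf r$ is a signed sum of at most $2^n$ basis elements. Each of them contains some $e_{N_\alpha}$ and has all its indices among the $l_\alpha$ and $\pm N_\alpha$. By (4.1), we may now replace $M(t_{2n},0)$ by the diagonal unitary operator $S(t_{2n})$.

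There are at least $N/2n$ pairwise disjoint tuples $(N_\alpha)$, and the corresponding vectors $\mathbf r$ are orthogonal. By Bessel's inequality, one of them contributes $O(N^{-1/2})$. For that tuple,
$$|f_0|\ge P^{-2n}-CPN^{-1/2}\ge\tfrac12P^{-2n}.$$

*Step 2 (from $f_{\beta-1}$ to $f_\beta$).* Fix a deterministic choice of indices and $1\le\beta\le2n$. For $\alpha>\beta$, the operator $M(t_\beta,0)X(h_\alpha)M(0,t_\beta)$ depends only on the path after $t_\beta$. Hence, for $w\in\mathcal X_{I_\beta}$,
$$f_\beta(u+w)=\big\langle\boldsymbol\xi',\Lambda^nM^{u+w}(t_\beta,t_{\beta-1})\,\mathbf v'\big\rangle,$$
where $\boldsymbol\xi'$ and $\mathbf v'=\Lambda^nM(t_{\beta-1},0)\mathbf v$ do not depend on $w$. On the event (4.2), Lemma 4.3 gives $|\boldsymbol\xi'|\le C$. The factors of $\mathbf v'$ are bounded by $C$ in $\mathcal H$ and by $CP$ in $\dot H^1$.

By Lemma 2.3(4), $f_\beta$ has a derivative $L$ on $\mathcal X_{I_\beta}$, with $\|L\|\le CP$ and remainder at most $CP^2\|w\|^{3/2}$. Moreover,
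$$L(\operatorname{Re}h_\beta)+iL(\operatorname{Im}h_\beta)=f_{\beta-1}.$$
Both $\operatorname{Re}h_\beta$ and $\operatorname{Im}h_\beta$ are $N^C$-profiles. So for $Q\ge N^C$, Lemma 3.2 gives
$$\mathbb P\big((4.2)\text{ holds},\ |f_{\beta-1}|\ge2/Q,\ |f_\beta|\le Q^{-C}\big)\le2/Q.$$
We use this with $Q=Q_\beta$, where $Q_1$ is a large power of $P$ and $Q_{\beta+1}=2Q_\beta^C$. We then sum over $\beta$ and over all choices of indices. Together with Step 1, this gives $|f_{2n}|\ge P^{-C}$ on (4.2), outside an event of probability $1/2P$. ∎

### 4.2. Absence of contraction via symplectic structure

**Proposition 4.4.** *Let $0\le t-s\le P$. Let $V$ be an $n$-dimensional subspace of $\Pi_n\mathcal H$ that is a measurable function of $u(s)$. With probability at least $1-1/P$, the space $M(t,s)V$ is $P^C$-regular and*
$$|M(t,s)v|\ge P^{-C}|v|\qquad\text{for all }v\in V.$$
*If $V$ is instead a function of $u(t)$, the same holds for $M(t,s)^*$.*

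**Proof.** The second assertion follows from the first, by Lemma 2.3(2) and Remark 3.3. For the first, take $[s,t]=[0,T]$. We may assume that $u$ is $P$-tame on $[0,T]$. By Lemma 2.3(1), we may also assume $T\ge1/P$.

Choose a partition $0=r_0<\dots<r_J=T$ with steps between $1/2P$ and $1/P$. Then $J\le2P^2$. Put $B_j=M(r_j,0)|_V$, and define Hilbert norms on $V$ by
$$q_j(v)^2=\sum_{j'\le j}|B_{j'}v|^2.$$
By Lemma 2.3(1) and (3),
$$\|B_jv\|_1\le P^{C_1}q_j(v). \tag{4.3}$$
Let $C_2$ be an exponent valid in Proposition 4.2 for all dimensions up to $n$. Set $Q_0=P^{C_1+10}$ and $Q_{k+1}=Q_k^{2C_2+1}$.

For $j<J$ and $0\le k\le n$, consider $B_j\colon(V,q_j)\to\mathcal H$. Let $V_{j,k}\subset V$ be spanned by its singular vectors with singular values at least $1/Q_k$. The space $B_jV_{j,k}$ depends only on the path up to $r_j$, and it is $Q_k^2$-regular by (4.3).

Let $A_j$ be the contraction associated with $M(T,r_{j+1})$ in Lemma 2.3(2). It depends only on the path after $r_{j+1}$. We apply Proposition 4.2 with parameter $Q_k^2$, for all $j$, $k$ and all possible dimensions. Outside an event of probability $P^{-2}$, we get
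$$|A_jM(r_{j+1},r_j)B_jv|\ge Q_k^{-2C_2}|B_jv|\qquad\text{for all }j,k\text{ and }v\in V_{j,k}. \tag{4.4}$$

Now let $v\in V$ be nonzero. Choose $j<J$ maximizing $|B_jv|$, and normalize so that $q_j(v)=1$. Then $|B_jv|\ge J^{-1/2}$ and $q_J(v)\le CJ^{1/2}$.

The operator $B_j$ has $n$ singular values. So for some $0\le k\le n$, none lies in $[1/Q_{k+1},1/Q_k)$. Thus $v=v'+v''$ with $v'\in V_{j,k}$ and $|B_jv''|\le1/Q_{k+1}$. Since $A_j$ is a contraction, (4.4) gives
$$|M(T,0)v|\ge|A_jM(r_{j+1},r_j)B_jv|\ge Q_k^{-2C_2}\Big(J^{-1/2}-\frac1{Q_{k+1}}\Big)-\frac C{Q_{k+1}}\ge\frac1{Q_{k+1}}.$$
Hence $|M(T,0)v|\ge P^{-C}q_J(v)$ on $V$. Both conclusions follow, from (4.3) and from $q_J(v)\ge|v|$. ∎

### 4.3. Proof of the criterion

Define the least expansion
$$\mathfrak m(t,s)=\min\{|M(t,s)v|:v\in V_s,\ |v|=1\}.$$

**Proposition 4.5.** *Let $s-r\ge1$, $t-s\ge1$ and $t-r\le P$. With probability at least $1-1/P$,*
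$$\mathfrak m(t,r)\ge P^{-C}\,\mathfrak m(t,s)\,\mathfrak m(s,r).$$

**Proof.** We may assume that $u$ is $P$-tame on $[r,t]$. We apply Propositions 4.2 and 4.4 with suitable powers of $P$, so that the exceptional events have total probability at most $1/P$. By Proposition 4.4, the spaces
$$M(t-1/P,s)V_s,\qquad M(s-1/P,r)V_r,\qquad\Xi=M(t,s)^*V_t$$
are $P^C$-regular.

Apply Proposition 4.2 on $[t-1/P,t]$ to the first space and to the orthogonal projection on $V_t$. It shows that the compression $V_s\to V_t$ of $M(t,s)$ has least singular value at least $P^{-C}\mathfrak m(t,s)$. The same is true of its adjoint. Therefore
$$|M(t,s)^*\xi|\ge P^{-C}\mathfrak m(t,s)|\xi|\qquad(\xi\in V_t).$$
Let $A$ be the orthogonal projection on $\Xi$. By duality,
$$|M(t,s)x|\ge P^{-C}\mathfrak m(t,s)|Ax|\qquad(x\in\mathcal H).$$

The projection $A$ depends only on the path after $s$. Since $\Xi$ is regular, $s_n(A\Pi_Q)\ge1/2$ when $Q$ is a large power of $P$. Now apply Proposition 4.2 on $[s-1/P,s]$ to the second space and to $A$. It gives $|AM(s,r)v|\ge P^{-C}\mathfrak m(s,r)|v|$ on $V_r$. The two bounds combine to the claim. ∎

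**Proof of Theorem 4.1.** Let $F(T)=\mathbb E\log\mathfrak m(T,0)$. By Lemmas 2.2 and 2.3(1),
$$\|\log\mathfrak m(T,0)\|_{L^2(\mathbb P)}\le T^2\qquad\text{for }T\ge a^{-C_*}. \tag{4.5}$$

*Step 1 (doubling).* Apply Proposition 4.5 with $P=T^4$, and use (4.5) on the exceptional event. We obtain $F(2T)\ge2F(T)-C\log T$.

In both $\dot L^2$ and $\dot H^1$ we have $s_n(M(T,0))\ge c\,\mathfrak m(T,0)$, because $V_0\subset\Pi_n\mathcal H$. Iterating along the times $2^kT$ therefore gives
$$\lambda_n+a\ge\frac{F(T)-C\log T}T. \tag{4.6}$$

*Step 2 (the first scale).* Let $T$ be a multiple of $T_0$ in $[a^{-C'},2a^{-C'}]$, where $C'$ is a large constant. Put $P=T^{10}$, and let $C_3\geq1$ be an exponent valid in Propositions 4.4 and 4.5. Outside an event of probability $CT^{-7}$, these propositions hold for all times in $T_0\mathbb Z\cap[0,T]$.

Call a window $[jT_0,(j+1)T_0]$ *good* if its least expansion is at least $P^{4C_3}$. Let $G$ be the number of good windows in $[0,T]$. Split $[0,T]$ into these windows and at most $G+1$ other intervals, using at most $2G$ cuts. Each cut and each of the other intervals costs at most a factor $P^{C_3}$. Hence
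$$\log\mathfrak m(T,0)\ge(G-1)C_3\log P.$$
With (4.5), this yields $F(T)\ge\mathbb EG-C\log T$.

Choose $K$ such that $a^{-K}\ge P^{5C_3}$. By Proposition 4.4, with probability at least $1-1/P$ we have $|M(T_0,0)v|\ge P^{-C_3}\|M(T_0,0)v\|_0$ on $V_0$. So each window is good with probability at least $\pi(K,T_0)-1/P$. Now (4.6) gives
$$\lambda_n+a\ge\frac{\pi(K,T_0)}{T_0}-\frac{C\log T}T.$$
The last term is at most $a$ when $C'$ is large. ∎

## 5. Finite-time growth via integrability

**Theorem 5.1** (Finite-time growth). *Given $K>0$ and $\gamma\in(0,1/2)$, there are $c_1,c_2>0$, independent of $a$ and $\mu$, such that the following holds for all small $a$. There is $T_0$ with*
$$1\le T_0\le c_1a^{-1/3}\log(1/a),\qquad\pi(K,T_0)\ge c_2a^{\gamma/2}.$$

### 5.1. Birkhoff coordinates

We use the following known result, rescaled to our normalization. The coordinates are constructed in [KP]. The statement on the frequencies is the first theorem of [KMMT].

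**Proposition 5.2** ([KP, KMMT]). *There is a real-analytic diffeomorphism $\Psi\colon\dot L^2\to\ell^2(\mathbb N^+;\mathbb C)$ with $\Psi(0)=0$ and $d\Psi(0)v=(\hat v(k))_{k\ge1}$. Near the origin it transforms the unperturbed KdV equation into*
$$\partial_t\Psi_k=i\big(k^3+\omega_k(\mathcal I)\big)\Psi_k,\qquad\mathcal I=\big(\tfrac12|\Psi_k|^2\big)_{k\ge1}.$$
*The map $\omega$ is real analytic from a neighborhood of $0$ in $\ell^2(\mathbb N^+;\mathbb R)$ to that space. Moreover, $d\omega(0)=\operatorname{diag}(c_k)$ with all $c_k\ne0$.*

In this section $\|\cdot\|$ is the $\ell^2$ norm. Let $\mathbf 1=(1,\dots,1,0,\dots)$, with $n$ ones. For small $\delta>0$, put
$$\mathcal G_\delta=\big\{u:\ \|(|\Psi_k(u)|)_k-\delta\mathbf 1\|\le\delta^{3/2}\big\}.$$
We remove the fast rotation by setting
$$Z_k=e^{-i\theta_k}\Psi_k(u),\qquad\dot\theta_k=k^3+\omega_k(\mathcal I).$$
As long as $\|Z\|\le2\sqrt n\,\delta$, Itô's formula gives
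$$dZ=\sqrt a\,e^{-i\theta}d\Psi(u)\,dW+O(a)\,dt,\qquad d\Psi(u)=d\Psi(0)+O(\delta). \tag{5.1}$$
We freeze $\theta$ when $Z$ leaves this ball.

**Lemma 5.3.** *For every small $\delta$, the mass $\mu(\mathcal G_\delta)$ has a positive lower bound independent of $a$ and $\mu$.*

**Proof.** *Step 1 (small balls).* We first prove the same for the set $\{\|u\|_0<\rho\}$, for any $\rho>0$. Suppose that its mass tends to zero along a sequence of invariant measures $\mu_j$. By (2.1), we may assume that the laws of $\mathcal E$ converge weakly. Let $e_*$ be the least point in the support of the limit.

The functional $\Gamma\mathcal E$ is weakly lower semicontinuous on bounded subsets of $\dot H^1$. It is positive for $u\ne0$, because $d\mathcal E(u)u>0$ and the $g_j$ span a dense subspace. By weak compactness, $\Gamma\mathcal E\ge\gamma_0>0$ on $\{\mathcal E\le e_*+1,\ \|u\|_0\ge\rho\}$.

For $e=e_*+\eta$, we have
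$$\mathcal L(e-\mathcal E)_+^3=3(e-\mathcal E)_+\big(\Gamma\mathcal E-(e-\mathcal E)\mathcal L\mathcal E\big).$$
Since $\mathcal L\mathcal E$ is bounded on $\{\mathcal E\le e_*+1\}$, for small $\eta>0$ the right-hand side is at least
$$\gamma_0(e-\mathcal E)_+-C'\mathbf 1_{\|u\|_0<\rho}-C'\mathbf 1_{\mathcal E\le e_*-\eta}.$$
Its integral against $\mu_j$ is therefore positive for large $j$. This contradicts (2.1).

*Step 2 (exciting $n$ modes).* Suppose $\|Z(0)\|\le\delta^2$, and put $t_*=\delta^4/a$. By Girsanov's theorem, we pass to a measure $\mathbb Q$ under which $\sqrt a\,dW$ acquires the drift $f\,dt$, where
$$\hat f(k)=(\delta/t_*)\,e^{i\theta_k}\mathbf 1_{k\le n}\qquad(k\ge1).$$
The second moment of the density on $[0,t_*]$ is at most $e^{C/\delta^2}$.

Under $\mathbb Q$, equation (5.1) gives $Z(t)=(t/t_*)\delta\mathbf 1+O(\delta^2)$ plus a martingale, up to the exit time. The supremum of this martingale has second moment $O(\delta^4)$. So $u(t_*)\in\mathcal G_\delta$ with $\mathbb Q$-probability at least $1/2$. By the Cauchy–Schwarz inequality, the original probability is at least $\frac14e^{-C/\delta^2}$. Step 1 and stationarity finish the proof. ∎

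### 5.2. The model system

Let $u(0)\in\mathcal G_\delta$, and take $\theta_k(0)=\arg\Psi_k(u(0))$. Let $\sigma$ be the first time at which $\|Z-\delta\mathbf 1\|=2\delta^{3/2}$. By (5.1) and Doob's inequality,
$$\mathbb P(\sigma\le T_0\mid u(0))\le CaT_0\delta^{-3}. \tag{5.2}$$

Let $v$ solve (1.2) with $v(0)\in V_0$. Since $u$ is continuous in $\dot H^4$, the function $v$ is continuous in $\dot H^3$ and $C^1$ in $\dot L^2$. Put $\Omega=(a\delta^2)^{1/3}$ and
$$X=-ie^{-i\theta}d\Psi(u)v,\qquad Y=\delta\Omega^{-1}d\mathcal I(u)v,\qquad y=(X,Y).$$
Before time $\sigma$, and for small $a$,
$$c\|v\|_0\le\|y\|\le a^{-1/2}\|v\|_0. \tag{5.3}$$

We differentiate the equations of Proposition 5.2 in the direction $v$ and use Itô's formula. This gives
$$dX_k=\Omega\,\frac{Z_k}\delta\,(d\omega(\mathcal I)Y)_k\,dt-i\sqrt a\,e^{-i\theta_k}d^2\Psi_k(u)[v,dW]+O(a\|v\|_0)\,dt,$$
$$dY_k=\frac\delta\Omega\Big(\sqrt a\,d^2\mathcal I_k(u)[v,dW]+O(a\|v\|_0)\,dt\Big).$$
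The errors are measured in $\ell^2$. In the same sense,
$$d^2\mathcal I_k(u)[v,g]=\operatorname{Re}\big(ie^{i\theta_k}X_k\overline{\hat g(k)}\big)+O(\delta\|v\|_0\|g\|_0).$$
Furthermore, $d\mathcal I_k(u)v=-\operatorname{Im}(\bar Z_kX_k)$. For $k\le n$ this implies
$$|\operatorname{Im}X_k|\le\Omega\delta^{-2}|Y_k|+2\delta^{1/2}|X_k|.$$

We pass to the time $\tau=\Omega t$. By Lévy's theorem, the processes $B_k(\tau)=\Omega^{1/2}\int_0^{\tau/\Omega}ie^{i\theta_k}d\bar\beta_k$ are independent complex Brownian motions. Since $\delta\sqrt a\,\Omega^{-3/2}=1$, the leading terms form the system
$$\begin{aligned}dX_k&=c_kY_k\,d\tau,&dY_k&=b_k\operatorname{Re}X_k\;d\operatorname{Re}B_k&&(k\le n),\\ dX_k&=0,&dY_k&=b_k\operatorname{Re}(X_k\,dB_k)&&(k>n).\end{aligned} \tag{5.4}$$

Call an adapted process $y$ an *$\varepsilon_1$-solution* if it solves (5.4) up to an additional drift and an additional diffusion coefficient, each of size at most $\varepsilon_1\|y\|$. Diffusion coefficients are measured in Hilbert–Schmidt norm. The estimates above show that our $y$ is a $C\delta^{1/2}$-solution up to time $\Omega\sigma$, once $a$ is small in terms of $\delta$. After that time we continue $y$ by (5.4).

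For $k\le n$, let $\mathcal Y_k$ be the plane with coordinates $(\operatorname{Re}X_k,Y_k)$. A family $y_1,\dots,y_n$ is *$\eta$-aligned* if each $y_k$ is within $\eta$ of a unit vector $\mathbf n_k\in\mathcal Y_k$.

**Lemma 5.4.** *For every $\varepsilon>0$ there are $L,\eta,\varepsilon_1>0$ with the following property. Let $y_1,\dots,y_n$ be $\varepsilon_1$-solutions that are $\eta$-aligned at time $0$. With conditional probability at least $1-\varepsilon$, the span of the $y_k(L)$ has an $\eta$-aligned basis, and*
$$\Big\|\sum x_ky_k(L)\Big\|\ge2\Big\|\sum x_ky_k(0)\Big\|\qquad\text{for all }x\in\mathbb R^n.$$

**Proof.** Write $\mathcal My$ for the solution of (5.4) at time $L$ with initial value $y$. The system preserves each $\mathcal Y_k$ and the orthogonal complement $\mathcal Y_\perp$ of their sum. On $\mathcal Y_\perp$, second moments grow at most linearly in time.

On $\mathcal Y_k$, the unit-time flows are i.i.d. matrices in $SL_2(\mathbb R)$ with finite moments. The noise matrix and its first two brackets with the drift span $\mathfrak{sl}_2$. So their law has a density, by Hörmander's theorem. By Furstenberg's theorem [BL, Part A, Chapters II–III], $L^{-1}\log\|\mathcal M\mathbf n\|$ converges in probability to a positive constant, uniformly over unit vectors $\mathbf n\in\mathcal Y_k$.

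Write $y_k(0)=\mathbf n_k+d_k$ with $\|d_k\|\le\eta$. Write $\mathcal M\mathbf n_k=\alpha_k\mathbf n_k'$ with $\alpha_k>0$ and $\|\mathbf n'_k\|=1$. For a large integer $L$, the Markov and Gronwall inequalities show that the following hold for all $k$, with probability at least $1-\varepsilon$:

- $\alpha_k\ge L$ and $\|\mathcal Md_k\|\le C_{\varepsilon,L}\,\eta$;
- the $\mathcal Y_\perp$-component of $\mathcal Md_k$ has norm at most $C_\varepsilon\sqrt L\,\eta$;
- $\|y_k(L)-\mathcal My_k(0)\|\le C_{\varepsilon,L}\,\varepsilon_1$.

Since $\mathcal M$ preserves area in $\mathcal Y_j$, the $\mathcal Y_j$-component of $\mathcal Md_k$ lies within $\eta/\alpha_j$ of the line $\mathbb R\mathbf n_j'$.

Choose $\eta$ small in terms of $\varepsilon$ and $L$, and then choose $\varepsilon_1$ small. We obtain
$$y_k(L)=\sum_jH_{jk}\mathbf n_j'+d_k',\qquad\|H-\operatorname{diag}(\alpha_k)\|\le1,\qquad\|d_k'\|\le C_\varepsilon\sqrt L\,\eta.$$
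Then $\|H^{-1}\|\le2/L$. The vector $\sum_k(H^{-1})_{kj}\,y_k(L)$ is therefore within $C_\varepsilon L^{-1/2}\eta$ of $\mathbf n_j'$. Both conclusions follow if $L$ was chosen large in terms of $\varepsilon$. ∎

### 5.3. Proof of finite-time growth

**Proof of Theorem 5.1.** Let $J=\lceil(K+1)\log_2(1/a)\rceil$. Choose $\varepsilon$, depending on $K$ and $\gamma$, such that $(1-\varepsilon)^J\ge a^{\gamma/4}$. Take $L,\eta,\varepsilon_1$ from Lemma 5.4. Fix $\delta$ with $C\delta^{1/2}\le\min(\eta,\varepsilon_1)$, and put $T_0=JL/\Omega$.

Suppose $u(0)\in\mathcal G_\delta$. For $k\le n$, let $v_k=2\cos(kx+\arg\hat u(0,k))$. Then $d\mathcal I(u(0))v_k$ equals $\delta$ times the $k$-th unit vector, up to $O(\delta^{3/2})$. Hence, for small $a$, the vectors $y$ associated with $\Omega\delta^{-2}v_k$ are $\eta$-aligned.

Apply Lemma 5.4 on $J$ consecutive intervals of length $L$. With conditional probability at least $a^{\gamma/4}$, we have $\|y(JL)\|\ge2^J\|y(0)\|$ for every $v(0)\in V_0$. If also $\sigma>T_0$, then (5.3) gives
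$$\|v(T_0)\|_0\ge ca^{1/2}2^J\|v(0)\|_0\ge a^{-K}\|v(0)\|_0.$$
By (5.2), the event $\sigma\le T_0$ has conditional probability at most $a^{1/2}$ for small $a$. Thus
$$\pi(K,T_0)\ge\mu(\mathcal G_\delta)\,(a^{\gamma/4}-a^{1/2}),$$
and Lemma 5.3 completes the proof. ∎

## 6. Chaos for the random equation

### 6.1. Positive exponents

**Proof of the Main Theorem.** We may assume $\gamma<1/2$. Take $K$ from Theorem 4.1, and then $T_0$ from Theorem 5.1. For small $a$,
$$\lambda_n\ge\frac{c_2}{c_1}\,\frac{a^{1/3+\gamma/2}}{\log(1/a)}-2a\ge a^{1/3+\gamma}.\qquad∎$$

### 6.2. Absence of synchronization

**Proof of Theorem 1.1.** Operator norms in this proof are taken in $\dot H^1$. By the last assertion of Theorem 4.1, the top exponent $\lambda$ of $\Phi$ in $\dot H^1$ is positive for small $a$. Fix such an $a$. Constants may now depend on $a$ and $\mu$.

*Step 1 (an unstable coordinate of the noise).* If $u$ is $T$-tame on $[0,T]$, then Lemma 2.3(3) shows that $M(T,0)$ lies within $T^C$ of an operator of finite rank. So the index of compactness of $\Phi$ is at most $-a<\lambda$. In this situation, the multiplicative ergodic theorem [LL] provides a random closed proper subspace of $\dot H^1$, outside which every vector grows under $\Phi(\cdot,1)$ with exact rate $\lambda$.

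For $f\in L^2(0,1;\dot H^p)$, extended by zero, put
$$v(t)=\int_0^t\Phi(t,s)f(s)\,ds.$$
The map $f\mapsto v(1)$ has dense range in $\dot H^1$, as one sees by concentrating $f$ near $s=1$. A closed proper subspace is null for a nondegenerate Gaussian measure. By Fubini's theorem, there is thus a deterministic $f$ with $t^{-1}\log\|v(t)\|_1\to\lambda$ almost surely along the integers.

After normalizing $f$, we can write $\sqrt a\,W(t)=z\int_0^tf+W'(t)$ for $t\geq0$. Here $z$ is a standard Gaussian variable independent of $W'$ and $u(0)$. We write $u=u_z$.

Let $u'$ solve (1.1) on $[1,\infty)$ with the same noise and with an independent initial value of law $\mu$. It does not depend on $z$. From time $1$ on, the pair $(u,u')$ has the law described in the theorem.

*Step 2 (times of uniform expansion).* Let $\eta>0$ and $\varepsilon=\lambda/20$. We claim that there are $R$ and arbitrarily large $T$ such that, with probability at least $1-\eta$, we have $\|v(T)\|_1\ge1$ and, for $0\le s\le t\le T$,
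$$\begin{gathered}\|u(s)\|_4\le Re^{\varepsilon(T-s)},\qquad\|\Phi(t,s)\|\le Re^{\lambda(t-s)+\varepsilon(T-s)},\\ \|v(s)\|_1\le Re^{-(\lambda-\varepsilon)(T-s)}\|v(T)\|_1.\end{gathered} \tag{6.1}$$

For a large integer $k$, put $r_j=1+jk$ and
$$\chi_j=\log\|\Phi(r_{j+1},r_j)\|-k\lambda,\qquad\chi_j'=\log\frac{\|v(r_{j+1})\|_1}{\|v(r_j)\|_1}-k\lambda.$$
By Kingman's theorem, $\mathbb E|\chi_j|=o(k)$. Since $\chi_j'\le\chi_j$, we have $|\chi_j'|\le2|\chi_j|-\chi_j'$. Moreover $\sum_{j<J}\chi_j'=o(J)$ almost surely. So $\zeta_j=|\chi_j|+|\chi_j'|$ satisfies
$$\sum_{j<J}\zeta_j\le3\sum_{j<J}|\chi_j|+o(J).$$

Call $l\le J$ *bad* if $\sum_{l'\le j<l}\zeta_j>\varepsilon k(l-l')/2$ for some $l'<l$. By the maximal inequality for sequences, at most $C(\varepsilon k)^{-1}\sum_{j<J}\zeta_j$ indices are bad. Take $k$ large and then $J$ large. Some deterministic $l\in[J/2,J]$ is then bad with probability at most $\eta/2$. Put $T=r_l$.

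By Lemma 2.2, there is $R'$, independent of $T$, such that with probability at least $1-\eta/2$,
$$\|u(s)\|_4\le R'+\sqrt{T-s}\quad(s\le T),\qquad\sup_{[0,1]}\|v\|_1\le R'\|v(1)\|_1,\qquad\|v(T)\|_1\ge1.$$
If $l$ is not bad, the complete blocks $[r_j,r_{j+1}]$ obey (6.1) with $\varepsilon/2$ in place of $\varepsilon$. By Lemma 2.3(1), the incomplete blocks contribute at most a constant times $e^{\varepsilon(T-s)/2}$. This proves the claim.

*Step 3 (spreading).* Fix $u(0)$, $W'$ and $u'$. Let $\mathcal Z$ be the set of $z$ for which the claim holds. For $z,z'\in\mathcal Z$, the difference $d=u_{z'}-u_z$ satisfies
$$d(t)=(z'-z)v(t)-\int_0^t\Phi(t,s)\,(d\,\partial_xd)(s)\,ds,$$
where $\Phi$ and $v$ are taken along $u_z$. By interpolation, $\|d\,\partial_xd\|_1\le C\|d\|_1^{5/3}\|d\|_4^{1/3}$.

Put $D=|z'-z|\,\|v(T)\|_1$. Suppose that $\|d(s)\|_1\le2RDe^{-(\lambda-\varepsilon)(T-s)}$ for $s\le t$. By (6.1), the integral is then at most
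$$C_RD^{5/3}\int_0^te^{\lambda(t-s)-\frac32\lambda(T-s)}ds\le C_RD^{5/3}e^{-\lambda(T-t)}.$$
For $D\le D_0(R)\le1$, a continuity argument shows that the assumed bound holds up to time $T$. It follows that $\|d(T)\|_1\ge D/2$. Interpolating again, $D\le C_R\|d(T)\|_0^{3/4}$.

Let $\mathcal Z_\rho=\{z\in\mathcal Z:\|u_z(T)-u'(T)\|_0<\rho\}$. Around each $z\in\mathcal Z_\rho$, take the interval of half-length $D_0/\|v(T)\|_1\le1$. We have just shown that $\mathcal Z_\rho$ fills at most a fraction $C_R\rho^{3/4}$ of it. Every compact subset of $\mathcal Z_\rho$ can be covered by such intervals with overlap at most two. Hence $\mathcal Z_\rho$ meets each unit interval in measure at most $C_R\rho^{3/4}$. We conclude that, for arbitrarily large $T$ and all $\rho$,
$$\mathbb P\big(\|u(T)-u'(T)\|_0<\rho\big)\le\eta+C_R\rho^{3/4}. \tag{6.2}$$

*Step 4 (all times).* We return to the pair in the statement of the theorem. Let $\mu_t$ be the conditional law of the stationary solution at time $0$, given the noise increments on $[-t,0]$. Then
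$$\mathbb E\,e^{-\|u(t)-u'(t)\|_0^2/\rho^2}=\mathbb E\iint e^{-\|x-x'\|_0^2/\rho^2}\,\mu_t(dx)\,\mu_t(dx').$$
The family $\mu_t$ is a martingale, and the kernel is positive definite. So this quantity is non-decreasing in $t$. Using (6.2) with $\sqrt\rho$ in place of $\rho$, we get for every $t\geq0$
$$e^{-1}\,\mathbb P\big(\|u(t)-u'(t)\|_0<\rho\big)\le\eta+C_R\rho^{3/8}+e^{-1/\rho}.$$
Let $\rho\to0$ and then $\eta\to0$. ∎

## Appendix A. Supplementary estimates for the linearized equation

**Proof of Lemma 2.3.** By approximation, we may carry out the computations for smooth $u$ and $v$.

(1) For $r=0,1,2$ this is the usual energy estimate. For $r=-1$, use the energy estimate for $\partial_x^{-1}v$. Then interpolate.

(2) Equation (1.2) reads $\partial_tv=\partial_x(-\partial_x^2-u)v$, and $-\partial_x^2-u$ is symmetric. It therefore preserves $\int(\partial_x^{-1}v)v'=\langle\mathsf Jv,v'\rangle$. This means $M^*\mathsf JM=\mathsf J$.

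For $G=M^*M$, it follows that $\mathsf JG\mathsf J^{-1}=G^{-1}$. Since $A^2=G(1+G)^{-1}$, we obtain
$$A^2\le G,\qquad A^2+\mathsf JA^2\mathsf J^{-1}=1.$$
The space $\Pi_n\mathcal H$ has dimension $2n$ and is invariant under $\mathsf J$. On it, the spectrum of $\Pi_nA^2\Pi_n$ is therefore symmetric about $1/2$. Hence $s_n(A\Pi_n)^2\ge1/2$.

(3) Extend $u$ by constants outside $[0,T]$, and let $\bar u$ be its mollification in time at scale $P^{-36}$. Then $\|u-\bar u\|_3\le P^{-2}$ and $\|\partial_t\bar u\|_3\le P^C$. We compute
$$\frac d{dt}\int\big((\partial_xv)^2-\bar uv^2\big)=-\int v^2\,\partial_t\bar u+2\int(\partial_x^2v+\bar uv)\,\partial_x\big((u-\bar u)v\big).$$
After an integration by parts, the right-hand side is at most $P^C\|v\|_0^2+CP^{-1}\|v\|_1^2$. Since $T\le P$, Gronwall's inequality gives
$$\sup\|v\|_1\le C\|v(0)\|_1+P^C\sup\|v\|_0.$$
We conclude by $\|v\|_0\le\|v\|_1^{1/3}|v|^{2/3}$ and Young's inequality.

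(4) For $t'\in I$, Duhamel's formula gives
$$M^{u+w}(t',s)v-M^u(t',s)v=-\int_s^{t'}M^u(t',r)\,\partial_x\big(w(r)M^{u+w}(r,s)v\big)\,dr.$$
By (1), this difference is $O(\|w\|\|v\|_1)$ in $\dot L^2$ and $O(\|v\|_1)$ in $\dot H^1$. It is therefore $O(\|w\|^{1/2}\|v\|_1)$ in $\dot H^{1/2}$. Now replace $M^{u+w}$ by $M^u$ inside the integral, using $|\partial_x(wv')|\le C\|w\|_3\|v'\|_{1/2}$. The same inequality bounds the resulting integral. ∎
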